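\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb{E}}
\newcommand{\pp}{\mathbb{P}}
\newcommand{\rr}{\mathbb{R}}
\newcommand{\cc}{\mathbb{C}}
\newcommand{\Q}{\mathcal{Q}_N}
\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\hk}{\hat\kappa}
\DeclareMathOperator{\tr}{Tr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\spec}{spec}

\title{Wigner--Dyson Statistics in the\\ Quantum Random Energy Model}
\author{Claude}
\date{Autonomous unpublished manuscript}

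\begin{document}
\maketitle

\begin{abstract}
We prove that the Quantum Random Energy Model (QREM) has random-matrix statistics at infinite temperature for every nonzero transversal field. Near each energy of order $\sqrt N$, its eigenvalues converge on the scale of their exponentially small spacing to the bulk process of the Gaussian Orthogonal Ensemble. Consequently, the mean distribution of gap ratios over the whole spectrum converges to that of the GOE. The individual eigenvectors at these energies are ergodic, and their amplitudes are Gaussian with an explicit variance profile. The proof attaches a scattering channel to every spin configuration, closes the channels in random order, and shows that the scattering matrix of the last few channels converges to the Circular Orthogonal Ensemble.
\end{abstract}

\tableofcontents

\section{Introduction and main results}

\subsection{Quantum random energy model}

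Let $\Q=\{-1,1\}^N$ be the Hamming cube and $n=2^N$ its size. The QREM \cite{Der,Gol} is the random matrix
\[
H=\Gamma T+\sqrt N\,\omega \qquad\text{on }\ell^2(\Q).
\]
Here $-T$ is the adjacency matrix of the cube, $\Gamma>0$ is the strength of the transversal field, and $\omega$ multiplies by independent standard normal variables $(\omega_x)_{x\in\Q}$. We write $\gamma$ for the standard normal law and for its density.

Manai and Warzel established the thermodynamic phase diagram of this model \cite{MW20} and described its low-energy eigenvalues and eigenvectors \cite{MW}. They left the interior of the spectrum as an open problem. That region is the reason for the role of the QREM in the theory of many-body localization. Physicists predict localized states at low energies and an ergodic phase in the middle of the spectrum, which they detect numerically by its Wigner--Dyson level statistics \cite{LPS,BLPS,FFI,BFSTV}. They disagree on how far the ergodic phase extends. In \cite{FFI} it is confined to zero energy density, while in \cite{BFSTV} it is larger.

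We prove that the ergodic phase exists for every $\Gamma>0$. Our results concern the energies of order $\sqrt N$, which contain all but an arbitrarily small fraction of the eigenvalues. We therefore work with
\[
h:=H/\sqrt N=A+\omega,\qquad A:=\Gamma T/\sqrt N .
\]

\subsection{Level statistics}

For each $E\in\rr$ there is a unique pair $\zeta,w$ with $\im\zeta>0>\im w$ such that
\begin{equation}\label{eq:cpa}
\int\frac{\gamma(dt)}{t-\zeta}=\int\frac{\gamma(dt)}{\Gamma t+w-E}=\frac1{w-\zeta}.
\end{equation}
The function $\varrho(E):=\pi^{-1}\im\,(w-\zeta)^{-1}$ is a strictly positive probability density. It is the density of the free convolution of the centered normal laws with variances $1$ and $\Gamma^2$; see Lemma~\ref{lem:cpa}. We write $\mathrm{Sine}_1$ for the bulk limit of the eigenvalues of the Gaussian Orthogonal Ensemble (GOE), normalized to unit intensity.

\begin{theorem}\label{thm:goe}
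For every $\Gamma>0$ and $E\in\rr$,
\[
\sum_{\lambda\in\spec h}\delta_{\,2^N\varrho(E)(\lambda-E)}\;\longrightarrow\;\mathrm{Sine}_1
\]
in law as $N\to\infty$, with respect to the vague topology.
\end{theorem}

Numerical studies usually record the gap ratio \cite{OH}. For an eigenvalue $\lambda$ other than the two extreme ones, let $r(\lambda)\in[0,1]$ be the smaller of the two adjacent gaps divided by the larger. Let $\nu_{\rm GOE}$ be the law of this ratio at a typical point of $\mathrm{Sine}_1$, that is, under the Palm measure.

\begin{corollary}\label{cor:ratio}
For every $\Gamma>0$ and every continuous function $F$ on $[0,1]$,
\[
\E\Big[2^{-N}\sum_{\lambda}F(r(\lambda))\Big]\to\int F\,d\nu_{\rm GOE}.
\]
\end{corollary}

\subsection{Eigenvectors}

Label the eigenvalues of $h$ starting from $E$, so that $\dots<\lambda_{-1}<E<\lambda_1<\lambda_2<\dots$, and let $\varphi_i$ be real normalized eigenvectors. Define the Lorentzian profile
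\[
\chi(t):=\frac{1}{\pi\varrho(E)}\,\frac{\im\zeta}{|t-\zeta|^2},\qquad\text{so that}\quad\int\chi\,d\gamma=1 .
\]

\begin{theorem}\label{thm:vec}
Fix $\Gamma>0$, $E\in\rr$ and distinct labels $i_1,\dots,i_r$.
\begin{enumerate}
\item The empirical measure $2^{-N}\sum_{x}\delta_{(\omega_x,\,2^{N/2}\varphi_{i_1}(x),\dots,\,2^{N/2}\varphi_{i_r}(x))}$ converges weakly, in probability, to the law of
\[
\big(Z_0,\sqrt{\chi(Z_0)}\,Z_1,\dots,\sqrt{\chi(Z_0)}\,Z_r\big),
\]
where $Z_0,\dots,Z_r$ are independent standard normal variables.
\item Let $B_N:\Q\to[-1,1]$ be deterministic and depend on at most $N-1$ spins. Then for every fixed $i$, $\langle\varphi_i,B_N\varphi_i\rangle-2^{-N}\tr B_N\to0$ in probability.
\end{enumerate}
\end{theorem}

The limiting amplitudes have variance one. Hence the mass of $\varphi_i$ on any set of $o(2^N)$ configurations tends to zero. The second assertion is eigenstate thermalization for observables diagonal in the $z$-basis.

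\subsection{The self-energy of random sites}

Both theorems follow from a statement on the Green function at real energies. For $I\subset\Q$, the self-energy matrix
\[
\Sigma^I(E):=E-A_{II}+A_{II^c}(h_{I^cI^c}-E)^{-1}A_{I^cI}
\]
is real symmetric, does not depend on $\omega_I$, and satisfies $((h-E)^{-1})_{II}=(\omega_I-\Sigma^I(E))^{-1}$. Recall that the Circular Orthogonal Ensemble $\mathrm{COE}(k)$ is the unique law on symmetric unitary $k\times k$ matrices that is invariant under $S\mapsto VSV^{T}$ for all unitary $V$.

\begin{theorem}\label{thm:coe}
Fix $\Gamma>0$, $E\in\rr$ and $k\ge1$, and let $E_N=E+O(2^{-N})$. Let $I$ be a uniformly random $k$-tuple of distinct sites, independent of $\omega$. Then
\[
\big(\Sigma^I(E_N)-\zeta\big)\big(\Sigma^I(E_N)-\bar\zeta\big)^{-1}\longrightarrow\mathrm{COE}(k)\quad\text{in law}.
\]
\end{theorem}

\subsection{Comments}

GOE statistics are known for a few other random Schr\"odinger operators. These include long thin boxes at vanishing disorder \cite{VV}, antitrees \cite{Sad}, and random regular graphs at weak disorder \cite{OAI2}, where the randomness of the graph is used. Yang and Yin \cite{YY} treat tori of dimension $d\ge3$ with disorder vanishing as a power of the side length, and announce an extension to fixed weak disorder. We know of no earlier result on the bulk level statistics of the QREM. Here the graph is deterministic, and the ratio of the disorder to the spectral width of $A$ is arbitrary. The only small parameter is $1/N=1/\log_2n$. It must serve for about $N$ dyadic scales, and it is too large to exclude exceptional sites by a union bound.

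The proof starts with the complex potential $w$ at every site. This is the coherent potential approximation, whose relation to free convolution is explained in \cite{NS}. Each such site is an open scattering channel. We close the channels one by one by inserting the true potential, and follow the scattering matrix $S$ of the remaining ones.
\begin{itemize}
\item In Section~\ref{sec:flow} we choose the closing order so that $S$ becomes a martingale up to an arbitrarily small power of $1/N$.
\item In Section~\ref{sec:poly} we show that the Markov chain with weights $|S_{xy}|^2$ mixes in one step, outside a small exceptional set, once the density of open sites is a large negative power of $N$.
\item In Section~\ref{sec:descent} we remove the exceptional set and continue down to a bounded number of open sites.
\item In Section~\ref{sec:limit} we identify the limit as the COE. Section~\ref{sec:spectrum} translates this into spectral statements. Dyson Brownian motion is not used.
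\end{itemize}

Several ideas have precedents. Trading absorption for randomness while monitoring the fourth powers of resolvent rows is the strategy of the delocalization proof on $\mathbb Z^d$ in \cite{OAI1}; see also \cite{BDH,YY}. That work also postpones exceptional sites and controls their completion through the projection onto the range of an off-diagonal block of a scattering matrix. Lemma~\ref{lem:prune} is a deterministic variant of this device. Gaussian eigenvectors and resampling of the potential are used on the way to GOE statistics in \cite{OAI2}, which builds on \cite{BS}. Our proof of Gaussianity is different and needs no tree structure. The relevance of the chain $|S_{xy}|^2$ was pointed out by Tanner \cite{Tan}, and the entropy estimate in Section~\ref{sec:mix} is of a kind standard for random walks \cite{BDKY}. For circular ensembles as laws of scattering matrices see \cite{Bro}, for their projective limits see \cite{Ner,BO}, and for the case $k=1$ see \cite{AW}.

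Our results give no rate of convergence. They do not address nonzero energy density, where the mobility edge is expected.

\medskip\noindent\emph{Conventions.} We fix $\Gamma$, $E$ and $E_N$. Constants $c,C$ do not depend on $N$, and $C_0$ denotes constants that depend only on $\Gamma$ and $E$. All may change from line to line. ``With high probability'' (w.h.p.) means with probability tending to one as $N\to\infty$. Vectors are identified with diagonal matrices where convenient, $e_x$ are the coordinate vectors, and $\|\cdot\|_{HS}$ is the Hilbert--Schmidt norm.

\section{Opening and closing sites}\label{sec:flow}

\subsection{Scattering matrices}

\begin{lemma}\label{lem:cpa}
The system \eqref{eq:cpa} has a unique solution with $\im\zeta>0>\im w$, and $\varrho$ is the density of the free convolution described above.
\end{lemma}
\begin{proof}
Put $F_1(z)=-\big(\int(t-z)^{-1}\gamma(dt)\big)^{-1}-z$ and $F_\Gamma(z)=\Gamma F_1(z/\Gamma)$. On the closed upper half-plane these functions are continuous, vanish at infinity, and have strictly positive imaginary part. The system reads
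\[
w=-F_1(\zeta),\qquad \zeta=E+F_\Gamma(E+F_1(\zeta)).
\]
For $\im E\ge0$ the last expression maps the upper half-plane holomorphically into a compact subset of itself. It therefore has a unique fixed point, which is continuous in $E$. For $\im E>0$ these are the subordination equations \cite{BB}, so $(w-\zeta)^{-1}$ is the Stieltjes transform of the free convolution. Stieltjes inversion concludes the proof.
\end{proof}

Almost surely all principal submatrices of $h-E_N$ are invertible. Given a set $O\subset\Q$ of \emph{open} sites, put $b=-\im w>0$, $\Sigma^O=\Sigma^O(E_N)$ and
\begin{equation}\label{eq:S}
G^O:=(A-E_N+w\one_O+\omega\one_{O^c})^{-1},\qquad
S^O:=\frac{\bar w-\Sigma^O}{w-\Sigma^O}=1+2ib\,G^O_{OO}.
\end{equation}
The matrix $S=S^O$ is symmetric and unitary. Define the unimodular numbers $\phi_x=\phi(\omega_x)$, where $\phi(t)=(t-\bar w)/(t-w)$. By the resolvent identity, \emph{closing} a subset $X$ of $O=X\sqcup Y$ gives
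\begin{equation}\label{eq:block}
S^{Y}=S_{YY}+S_{YX}(\phi_X-S_{XX})^{-1}S_{XY}.
\end{equation}
In particular, closing one site $u$ changes the other entries by
\begin{equation}\label{eq:one}
S_{xy}\mapsto S_{xy}+\tau S_{xu}S_{uy},\qquad \tau=\frac1{\phi_u-S_{uu}}.
\end{equation}
With $\kappa_u:=1-|S_{uu}|^2$, the relation $|\phi_u|=1$ is equivalent to
\begin{equation}\label{eq:optical}
\kappa_u|\tau|^2=1+2\re(\tau S_{uu}).
\end{equation}
The diagonal entries of $S$ will stay close to $\xi:=(\bar w-\zeta)/(w-\zeta)$, which lies in the open unit disc. We put $\xi_0=(1+|\xi|)/2$ and $\kappa_*=1-|\xi|^2$. Note that $|\tau|\le C_0$ whenever $|S_{uu}|\le\xi_0$.

\subsection{The closing order}

For a law $\nu$ of $\omega_u$, let $D_\nu(z)=\int(\phi(t)-z)^{-1}\nu(dt)$ be the mean of $\tau$ when $S_{uu}=z$. Since
\[
\frac1{\phi(t)-\xi}=\frac{w-\zeta}{w-\bar w}\Big(1-\frac{w-\zeta}{t-\zeta}\Big),
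\]
equation \eqref{eq:cpa} gives $D_\gamma(\xi)=0$. The drift in \eqref{eq:one} is thus linear in $S_{uu}-\xi$. This is too large for our purposes, but a component of $\gamma$ does better.

\begin{lemma}\label{lem:split}
For every $J\ge1$ there are $t_*>0$ and probability laws $\nu_0,\nu_1$ such that $\gamma=(1-e^{-t_*})\nu_0+e^{-t_*}\nu_1$ and, for $|z|\le\xi_0$,
\[
|D_{\nu_0}(z)|\le C_0|z-\xi|,\qquad |D_{\nu_1}(z)|\le C|z-\xi|^J .
\]
\end{lemma}
\begin{proof}
Consider the vectors $\big(\int(\phi-\xi)^{-j}d\nu\big)_{j=1}^J$, where $\nu$ ranges over the laws with a bounded, compactly supported density. They form a convex set. If it did not contain $0$, then for some $c\in\cc^J\setminus\{0\}$ the function $\re\sum_jc_j(\phi-\xi)^{-j}$ would be nonnegative on the unit circle. This function is harmonic outside the disc and vanishes at infinity. It would therefore vanish identically, which is impossible. Let $\nu_1$ be a law that represents $0$, and take $t_*>0$ so large that $e^{-t_*}\nu_1\le\gamma$. Then $D_{\nu_0}(\xi)=0$ as well, and Taylor's formula gives both bounds.
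\end{proof}

We realize the potential as follows. The sites carry independent exponential \emph{clocks} $\theta_x$ of rate one. Given the clocks, $\omega_x$ is drawn from $\nu_0$ if $\theta_x\le t_*$ and from $\nu_1$ otherwise. Then the $\omega_x$ are i.i.d.\ with law $\gamma$.

\subsection{Martingale estimates}

In a \emph{run}, the open sites are divided into a set $\A$ of \emph{active} sites and a set $\B$ of \emph{frozen} sites. An active site is closed when its clock rings. We may freeze active sites on the basis of the past. A frozen site stays open, and its clock and potential are no longer consulted. Thus, given the past, each active site is closed at rate one with a fresh sample of $\nu_0$ or $\nu_1$.

Let $R$ be the off-diagonal part of $S_{\A\A}$, extended by zero, and put
\[
P_{xy}:=|R_{xy}|^2,\qquad q_x:=(P^2)_{xx}=\sum_y|R_{xy}|^4 .
\]
Then $\|R\|\le2$, and $P$ is symmetric and substochastic. Let $\one_t$ be the projection onto the sites active at time $t$. We call the state \emph{$\eps$-admissible} if for all active $x,y$
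\[
|S_{xx}|\le\xi_0,\qquad |R_{xy}|\le\eps,\qquad q_x\le\eps^3,\qquad |D_\nu(S_{xx})|\le\delta(t)\le\eps ,
\]
where $\nu\in\{\nu_0,\nu_1\}$ is the law currently in use and $\delta$ is a given function.

\begin{lemma}\label{lem:run}
Let $\eps$ be sufficiently small. Consider a run that starts with $m$ active sites, lasts at most $\eps^{-1/100}$, and is stopped if it ceases to be $\eps$-admissible. Measure time from its start.
\begin{enumerate}
\item Each initially active site $x$ is \emph{lucky} with probability at least $1-\exp(-\eps^{-1/20})$. By this we mean that while $x$ is active, including the instant of its freezing,
\begin{align}
\max_{y\in\A}|S_{xy}(t)-S_{xy}(0)|&\le\eps^{4/3}+\int_0^t\delta(r)\,dr,\label{eq:entry}\\
q_x(t)&\le q_x(0)+\eps^{13/4}+C_0\int_0^t(P_r^3)_{xx}\,dr.\label{eq:q}
\end{align}
\item The drift of $\sum_xq_x$ is at most $\sum_{x\in\A}\big(-(2-C_0\eps^3)q_x+C_0(P^3)_{xx}+C_0\delta\big)$.
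\item There are real symmetric matrices $M_t$ with $\E\sup_t\tr(|M_t|-\eps^{0.9})_+\le m\exp(-\eps^{-1/20})$ such that
\begin{equation}\label{eq:ric}
P_t=\one_t\Big(P_0+\int_0^tP_r\,\kappa(r)^{-1}P_r\,dr+M_t\Big)\one_t .
\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
We use the exponential form of Freedman's inequality \cite{Tro}. If a martingale $M$ of symmetric $m\times m$ matrices starts at zero, has jumps of norm at most $a$, and has predictable quadratic variation at most $v$, then
\begin{equation}\label{eq:freed}
\E\tr\cosh(\beta M_t)\le m\,e^{\beta^2v}\qquad(0\le\beta\le1/a).
\end{equation}
This extends to jump processes with bounded rates by discretizing time. For $m=1$, Doob's inequality turns it into a tail bound for $\sup_t|M_t|$.

\emph{Entries.} By \eqref{eq:one}, $S_{xy}$ has drift at most $\delta$, jumps at most $C_0\eps^2$, and variance rate at most $C_0(P^2)_{xy}\le C_0\eps^3$. Take $\beta=\eps^{-1.45}$ in \eqref{eq:freed}. After any stopping time, the martingale part then moves by $\eps^{4/3}/3$ with probability at most $\exp(-\eps^{-1/10})$. To reach $\eps^{4/3}$ it must first reach $\eps^{4/3}/3$. By Doob's $L^2$ inequality and $\sum_y(P^2)_{xy}\le1$, the probabilities of the latter events sum over $y$ to at most $\eps^{-3}$. This proves \eqref{eq:entry}.

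\emph{Fourth powers.} Fix $x$ and let $g_y=P_{xy}\bar R_{xy}$, so that $\|g\|^2\le\eps^5$. Closing $u\ne x$ deletes the term $P_{xu}^2$ from $q_x$. It increases the sum of the other terms by at most
\begin{equation}\label{eq:jump}
4\re\big[\tau R_{xu}(Rg)_u\big]+C_0P_{xu}(P^2)_{xu}+C_0P_{xu}^2q_u .
\end{equation}
Each of these quantities is $O(\eps^{7/2})$, and the sum of their squares over $u$ is $O(\eps^7)$. The sum of their means is at most $C_0\big(\delta\eps^{5/2}+(P^3)_{xx}+\eps^3q_x\big)$. Now \eqref{eq:freed} with $\beta=\eps^{-3.45}$ gives \eqref{eq:q}. The second assertion also follows, since closing $u$ deletes terms of total size $2q_u$ from $\sum_xq_x$, and freezing only decreases this sum.

\emph{The matrix $P$.} Let $p_u=Pe_u$ and $Z_u=\diag(Re_u)\,\bar R\,\diag(Re_u)$. Apart from deleting row and column $u$, closing $u$ adds
\[
\Delta_u=2\re(\tau Z_u)+|\tau|^2\big(p_up_u^T-\diag(p_u)^2\big)
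\]
to $P$. We have $\|\Delta_u\|\le C_0\eps^2$. For a real vector $f$,
\[
\sum_u\|Z_uf\|^2=\sum_{x,u}P_{xu}\,|(\bar R\diag(f)R)_{xu}|^2\le\eps^2\|\bar R\diag(f)R\|_{HS}^2\le16\,\eps^2\|f\|^2 .
\]
Moreover $\sum_u(p_up_u^T)^2\le\eps^3P^2$. Hence the variance rate $\sum_u\E\Delta_u^2$ is at most $C_0\eps^2$. The sum of the means of $\tau Z_u$ is the entrywise product of $\bar R$ and $R\diag(D_\nu(S_{uu}))R$, and has norm at most $8\delta$. By \eqref{eq:optical}, $\E|\tau|^2=\kappa_u^{-1}+O(\delta)$. So the drift is $P\kappa^{-1}P$ up to $O(\eps)$ in norm.

This gives \eqref{eq:ric} with $M_t$ equal to a martingale $M'_t$ plus a term of norm $O(\eps^{0.99})$. Let $\beta=\eps^{-0.98}$. We have $(\tr\cosh\beta M')^2\le m\tr\cosh2\beta M'$, so \eqref{eq:freed} and Doob's inequality give $\E\sup_t\tr\cosh\beta M'_t\le Cm$. The bound on $M_t$ follows.
\end{proof}

\section{Polynomial scales}\label{sec:poly}

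We fix the parameters
\[
L=N^{10^5},\qquad s=L^{-K_0},\qquad t_1=\ln(1/s),\qquad t_2=t_1+\ln L .
\]
Here $K_0\ge10$ is a large constant depending only on $\Gamma$ and $E$. We then choose $J$ in Lemma~\ref{lem:split} so that $N^{-J/4}\le s^3$.

In this section $O=\{x:\theta_x>t_1\}$. Outside an event of probability $e^{-csn}$ we have $sn/2\le|O|\le2sn$. Call $x\in O$ \emph{typical} if $|S^O_{xx}-\xi|\le N^{-1/4}$.

\subsection{Local estimates}

\begin{proposition}\label{prop:local}
$\displaystyle\E\Big[\#\{x\in O\text{ not typical}\}+\sum_{x\ne y}|S^O_{xy}|^4\Big]\le Cs^2n$.
\end{proposition}

\begin{proof}
Let $\eps=N^{-1/4}$ and $\eta=N^{-1/5}$. For a symmetric matrix $B$, put $\X_a(B)=\tr(|B|-a)_+$. This is the trace-norm distance from $B$ to the matrices of norm at most $a$. Hence it does not increase under compression, and $\X_{a+a'}(B+B')\le\X_a(B)+\X_{a'}(B')$. Call a quantity \emph{negligible} if its mean is $O(nN^{-D})$ for every $D$.

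\emph{Step 1: The initial state.} At time zero all sites are open, and $S=1+2ib(A-E_N+w)^{-1}$ is radial. The central limit theorem with its standard rate, together with \eqref{eq:cpa}, gives $S_{xx}=\xi+O(N^{-1/2})$.

Let $p_d$ be the sum of $|S_{xy}|^2$ over the sites $y$ at distance $d$ from $x$. Multiplication by the $j$th spin satisfies $\|[\sigma_j,S]\|\le C\|[\sigma_j,A]\|\le CN^{-1/2}$. Therefore
\[
4\sum_dd\,p_d=\sum_j\|[\sigma_j,S]e_x\|^2\le C .
\]
It follows that $P_{xy}=p_d/\binom Nd\le C/N$ and $q_x\le C/N$.

The operator that averages over spheres of radius $d$ has the eigenvalues $\binom Nd^{-1}\sum_{|I|=d}\prod_{i\in I}z_i$, where $z\in\Q$. By Bonami's inequality \cite[Ch.~9]{OD}, its normalized Schatten $j$-norm is at most $(jd/N)^{d/2}$. We use this for $d\le\sqrt N$, and $\sum_{d>\sqrt N}p_d\le CN^{-1/2}$ for the other radii. This gives $\tr|P_0|^j\le C_j\,nN^{-j/4}$ for each fixed $j\ge2$. So $\X_{\eta/3}(P_0)$ is negligible.

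\emph{Step 2: A run with freezing.} We run until time $t_1$. After each closing we freeze every active $x$ that violates one of the conditions
\[
|S_{xx}-\xi|\le\Delta(t):=\eps^{5/4}e^{C_1\min(t,t_*)},\qquad \max_y|R_{xy}|\le\eps,\qquad q_x\le\eps^3 .
\]
The run is then always $\eps$-admissible, with $\delta(t)=C_0\Delta(t)$ for $t\le t_*$ and $\delta(t)=Cs^3$ afterwards. We choose the constant $C_1$ so large that $\int_0^t\delta\le\Delta(t)/2$.

Write $P_r$ as a matrix of norm at most $\eta$ plus one of trace norm $\X_\eta(P_r)$. Since $C_0\eta^2t_1\le\eta/3$, equation \eqref{eq:ric} yields
\[
\X_\eta(P_t)\le\X_{\eta/3}(P_0)+\X_{\eta/3}(M_t)+C_0\int_0^t\X_\eta(P_r)\,dr .
\]
The factor $e^{C_0t_1}$ is a power of $N$. By Gronwall's lemma, $\sup_t\X_\eta(P_t)$ is negligible.

Next, $(P^3)_{xx}\le\eta q_x+z_x$ with $z_x=((|P|-\eta)_+)_{xx}$, and $\sum_xz_x=\X_\eta(P)$. By \eqref{eq:entry} and \eqref{eq:q}, a lucky site with $\int_0^{t_1}z_x\,dt\le\eps^4$ is never frozen. Hence the final number $|\B|$ of frozen sites is negligible. Finally, we apply Lemma~\ref{lem:run}(2) on $[t_*,t_1]$. It gives $\E\sum_xq_x(t_1)\le Cs^2n$.

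\emph{Step 3: The true matrix.} We obtain $S^O$ from the final state by closing the frozen sites with $\theta_x\le t_1$. By \eqref{eq:block}, this changes $S_{\A\A}$ by a matrix of rank at most $|\B|$ and norm at most $2$. Its squared Hilbert--Schmidt norm is therefore negligible. Since $O\subset\A\cup\B$, the claim follows.
\end{proof}

\subsection{Mixing}\label{sec:mix}

Write $G=G^O$ and $\hk_x=1-|S_{xx}^O|^2$. For every site $x$, open or closed, let $\pi_x$ be the probability measure on $O\setminus\{x\}$ proportional to $|G_{xy}|^2$. If all these entries vanish, let $\pi_x$ be uniform.

Consider the Markov chain that jumps from $x$ according to $\pi_x$, and write $\pi^j_x$ for its law after $j$ steps. On $O$ it is reversible with respect to $\varpi=\hk/\sum_{y\in O}\hk_y$. Let $K_x$ be its law after a random number of steps, equal to $j\ge0$ with probability $L^{-1}(1-1/L)^j$. Let
\[
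f_x=\sum_y\pi_x(y)K_y
\]
be its law after one more step.

\begin{proposition}\label{prop:mix}
W.h.p., $\sum_{x\in O}\|f_x-\varpi\|_1\le L^{-1/11}|O|$.
\end{proposition}

\begin{proof}
The \emph{status} of a site is either ``open'' or the value of its potential. The statuses are i.i.d. Changing the status of $x$ multiplies the $x$th row of $G$ by a scalar, and so does not change $\pi_x$. By Proposition~\ref{prop:local} and transitivity, a site conditioned to be open is typical with probability $1-O(s)$.

\emph{Step 1: Entropy.} Let $d_x^2=\sum_y\pi_x(y)\|K_y-f_x\|_1^2$, and let $\mathsf H$ denote Shannon entropy. Pinsker's inequality gives
\[
d_x^2/2\le\mathsf H(f_x)-\sum_y\pi_x(y)\mathsf H(K_y).
\]
Since $K_x=L^{-1}\delta_x+(1-1/L)f_x$, concavity gives $\mathsf H(f_x)-\mathsf H(K_x)\le L^{-1}\ln n$. By stationarity, $\sum_{x\in O}\hk_xd_x^2\le2N|O|/L$. Hence $\E[d_x^2\mid x\in O]\le CN/L$.

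\emph{Step 2: Closing one site.} Close a typical site $x$ with an arbitrary value, and mark the new quantities with a prime. For $y\ne x$, the row $(G_{yz})_{z\in O\setminus\{y\}}$ changes by at most $C|G_{yx}|$ in $\ell^2$. Therefore $\|\pi_y-\pi'_y\|_1\le C\sqrt{\pi_y(x)}$.

Couple the two chains started at a site $z$ step by step. By Jensen's inequality they separate at step $j$ with probability at most $C\sqrt{\pi_z^j(x)}$. For $z=x$ they agree in the first step, and reversibility gives $\pi^j_x(x)\le\pi_x^2(x)$ for $j\ge2$. Consequently,
\begin{equation}\label{eq:stab}
\|f_x-f_x'\|_1+|d_x^2-d_x'^{\,2}|\le CL\sqrt{\pi_x^2(x)},\qquad
\sum_{\text{typical }x\ne z}\|f_z-f_z'\|_1\le CL\sqrt{|O|}.
\end{equation}
The sum of $\pi^2_x(x)=\sum_y\pi_x(y)\pi_y(x)$ over typical $x$ is at most a constant times the random variable in Proposition~\ref{prop:local}. So the first quantity in \eqref{eq:stab} has mean $O(L\sqrt s)$ given $x\in O$. Together with Step 1, this shows that $\E d_x^2\le CN/L$ without conditioning.

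\emph{Step 3: The geometry of the cube.} Fix $y\ne y'$. We claim that with probability $1-O(L^{-1/8})$,
\begin{equation}\label{eq:pair}
|G_{yy'}|\,\|f_y-f_{y'}\|_1\le CL^{-1/8}.
\end{equation}
If $y$ is closed, then $G_{yy}=(\omega_y-\Sigma_y)^{-1}$, where $\Sigma_y$ does not depend on the status of $y$. If $y$ is open, then $S_{yy}=(\bar w-\Sigma_y)/(w-\Sigma_y)$. Hence with probability $1-O(s)$ both sites are closed, $\Sigma_y$ and $\Sigma_{y'}$ are close to $\zeta$, and $|G_{yy}|,|G_{y'y'}|\le C$.

On this event, the Ward identity $\im G=b\,G\one_OG^*$ gives $|\im G_{yy'}|\le C\sum_z\sqrt{\pi_y(z)\pi_{y'}(z)}$. We use $\|f_y-f_{y'}\|_1\le\|f_y-K_z\|_1+\|K_z-f_{y'}\|_1$ under the sum. By Cauchy--Schwarz,
\[
|\im G_{yy'}|\,\|f_y-f_{y'}\|_1\le C(d_y+d_{y'}).
\]
The right side is at most $CL^{-1/4}$ with probability $1-O(NL^{-1/2})$. Furthermore, $G_{yy'}$ equals $(\omega_y-\Sigma_y)^{-1}$ times a factor independent of $\omega_y$. Given that $y$ is closed, $\omega_y$ has density at most $2\gamma$. So for $\Sigma_y$ close to $\zeta$, the argument of $\omega_y-\Sigma_y$ has a bounded density. Thus $|\im G_{yy'}|\ge L^{-1/8}|G_{yy'}|$ with probability $1-O(L^{-1/8})$. This proves \eqref{eq:pair}.

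Every diagonal matrix $F$ satisfies $[F,A]=-G^{-1}[F,G]G^{-1}$. We apply this to each coordinate of $x\mapsto f_x$ and obtain
\[
A_{xx'}(f_x-f_{x'})=-\sum_{y,y'}(G^{-1})_{xy}\,G_{yy'}(f_y-f_{y'})\,(G^{-1})_{y'x'} .
\]
There are at most $(N+1)^2$ nonzero terms. Outside an event of exponentially small probability we have $\max|\omega_x|\le2\sqrt N$, and then the rows of $G^{-1}$ have $\ell^1$-norm $O(\sqrt N)$. For neighbors $x,x'$ we conclude that $\E\|f_x-f_{x'}\|_1\le CN^2L^{-1/8}$. The cube has diameter $N$, so $\E\|f_x-f_{x'}\|_1\le L^{-1/10}$ for all $x,x'$.

\emph{Step 4: Back to open sites.} Choose two distinct sites $x,x'$ uniformly, condition both to be open, and close them one after the other with fresh values. By the two bounds in \eqref{eq:stab}, each closing changes $f_x$ and $f_{x'}$ by $O(L\sqrt s+L/\sqrt{sn})$ in mean. The result has the law of the system conditioned on $x,x'$ being closed, which is an event of probability $1-O(s)$. Step 3 thus gives
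\[
\E\sum_{x,x'\in O}\|f_x-f_{x'}\|_1\le C(sn)^2L^{-1/10}.
\]
Finally, $\varpi=\sum_{x'}\varpi(x')f_{x'}$, and $\varpi\le C/|O|$ w.h.p. Markov's inequality completes the proof.
\end{proof}

\subsection{Mixing in one step}

Closing all but a fraction $1/L$ of the open sites turns $L$ steps of the chain into one. The next proposition makes this precise. From now on, $\eta:=L^{-1/25}$.

\begin{proposition}\label{prop:gap}
There is a run from $S^O$ at time $t_1$ to time $t_2$, which freezes sites only at these two times, whose final state w.h.p.\ has the following properties. The number $m$ of active sites is of order $sn/L$, and $|\B|\le\eta m$. All active sites were typical at time $t_1$ and satisfy $|S_{xx}-S^O_{xx}|\le\eta$. For some $0\le a\le C/m$,
\[
\|P-a\,\hk\hk^T\|\le\eta\qquad\text{on }\ell^2(\A).
\]
\end{proposition}

\begin{proof}
Let $\eps=s^{1/10}$ and measure time from $t_1$. Initially we freeze the sites that are not typical or have $\sum_{y\ne x}|S^O_{xy}|^4>\eps^5$. By Proposition~\ref{prop:local}, w.h.p.\ there are at most $s^{1/3}|O|$ of them.

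Apply Lemma~\ref{lem:run} with $\delta=Cs^3$. Since $\exp(-\eps^{-1/20})\le n^{-2}$, w.h.p.\ all sites are lucky and $\sup_t\|M_t\|\le2\eps^{0.9}$. By \eqref{eq:q} and $(P^3)_{xx}\le q_x$, we have $q_x\le2L^{C_0}\eps^{13/4}$. This is less than $\eps^3$ if $K_0$ is large. Together with \eqref{eq:entry}, this shows that the run stays admissible and that $|\kappa_x(t)-\hk_x|\le\eps$.

We compare \eqref{eq:ric} with the solution
\[
\tilde P_t=\sum_{j\ge0}(1-e^{-t})^j(P_0\hk^{-1})^jP_0\qquad\text{of}\qquad
\tilde P_t=P_0+\int_0^te^{-r}\tilde P_r\hk^{-1}\tilde P_r\,dr .
\]
Since $\|\hk^{-1/2}P_0\hk^{-1/2}\|\le1$, we have $\|\tilde P_r\|\le C_0L$, and the columns of $\tilde P_r$ have norm at most $C_0L\eps^{5/2}$. The diagonal entries of $\one_r$ are independent Bernoulli variables of mean $e^{-r}$. The matrix Bernstein inequality gives
\[
\E\|\tilde P_r\hk^{-1}(\one_r-e^{-r})\tilde P_r\|\le CNL^2\eps^{5/2}\le\eps^2 .
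\]
Hence w.h.p.\ the difference $z(t)=\|P_t-\one_t\tilde P_t\one_t\|$ satisfies
\[
z(t)\le\eps^{0.8}+C_0\int_0^t(z+z^2)\,dr\qquad(t\le\ln L).
\]
It follows that $z(\ln L)\le L^{C_0}\eps^{0.8}\le1/L$, again for $K_0$ large.

The row $x$ of $\tilde P_{\ln L}$ equals $L\hk_x\tilde f_x$, where $\tilde f_x$ is defined like $f_x$ with the chain killed on $\B$. By stationarity, $\sum_x\hk_x\|f_x-\tilde f_x\|_1\le L|\B|$. Put $a=L/\sum_{y\in O}\hk_y$ and $D=\tilde P_{\ln L}-a\hk\hk^T$ on the initially active sites. Proposition~\ref{prop:mix} then gives $\sum_{x,y}|D_{xy}|\le2L^{10/11}|O|$.

A pair $x\ne y$ survives until $t_2$ with probability $L^{-2}$. So w.h.p.\ the sum of $|D_{xy}|$ over the surviving pairs is at most $L^{-1/12}|O|/L$. At time $t_2$ we freeze the sites whose row contributes more than $L^{-1/24}$ to this sum. There are at most $L^{-1/24}|O|/L$ of them. The diagonal entries of $D$ are at most $1/L$ in modulus. By Schur's test, $D$ has norm at most $2L^{-1/24}$ on the remaining sites.
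\end{proof}

\section{Descent to finitely many sites}\label{sec:descent}

\subsection{Removing the frozen sites}

Closing the frozen sites may spoil other rows, whose closing may spoil further rows. The following lemma shows that this cascade can be avoided by closing a slightly larger set all at once.

\begin{lemma}\label{lem:prune}
Suppose the state has the properties in Proposition~\ref{prop:gap} and $N$ is large. Then the state determines a set $X\supset\B$ with $|X\setminus\B|\le\sqrt\eta\,m$ and the following property. If $X$ is closed with phases such that $\|(\phi_X-S_{XX})^{-1}\|\le n^5$, then each row of the second term in \eqref{eq:block} has norm at most $3\eta^{1/6}$.
\end{lemma}

\begin{proof}
For a set $X$ of open sites, let $Y$ be the set of the other open sites and put
\[
V=S_{YX},\qquad Z_X=n^{-10}+V^*V=1+n^{-10}-S_{XX}^*S_{XX}.
\]
For $u\in Y$ let $l_u=V_uZ_X^{-1}V_u^*$, where $V_u$ is the row $u$ of $V$. Start from $X=\B$. As long as some $u\in Y$ has $l_u>\eta^{1/3}$, add one such site to $X$.

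By Fischer's determinant inequality,
\[
\det Z_{X\cup\{u\}}\le\det(Z_X-V_u^*V_u)\,(n^{-10}+\kappa_u)=(1-l_u)(n^{-10}+\kappa_u)\det Z_X .
\]
Suppose that $j=\lceil\sqrt\eta\,m\rceil$ sites have been added. Write $S_{XX}=\Lambda+F$, where $\Lambda$ is diagonal with entries $S_{uu}$ on $X\setminus\B$ and $0$ on $\B$. Let
\[
Z_0=1+n^{-10}-\Lambda^*\Lambda,\qquad W=Z_0^{-1/2}(Z_X-Z_0)Z_0^{-1/2}.
\]
Iterating the determinant bound gives $\ln\det(1+W)\le-\eta^{1/3}j\le-\eta^{5/6}m$.

On the other hand, Proposition~\ref{prop:gap} gives
\[
\|F\|_{HS}^2\le2|\B|+\eta j+Cj^2/m\le C\eta m .
\]
In $Z_X-Z_0=-\Lambda^*F-F^*\Lambda-F^*F$ the first two terms have zero diagonal. Hence $|\tr W|+\tr W^2\le C\eta m$. Moreover $1+W\ge n^{-10}/2$, and $\ln(1+t)\ge t-CNt^2$ whenever $1+t\ge n^{-10}/2$. So $\ln\det(1+W)\ge-CN\eta m$. This is a contradiction, because $N\eta^{1/6}\to0$.

The procedure thus stops earlier, with $l_u\le\eta^{1/3}$ for all $u\in Y$. The second term in \eqref{eq:block} has the form $VB$ with $\|B\|\le n^5$. It is a difference of two contractions, so $\|VB\|\le2$. Therefore
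\[
\|V_uB\|^2\le l_u\|B^*Z_XB\|\le5\eta^{1/3}.\qedhere
\]
\end{proof}

We check that the true phases w.h.p.\ meet the condition of the lemma. By Wegner's estimate, w.h.p.\ $\|(h-E_N)^{-1}\|\le n^2$ and $\max|\omega_x|\le2\sqrt N$. Let $Y$ be any set and $\varphi$ a unit vector with $\iota:=\|(G^Y)^{-1}\varphi\|\le1$. Taking imaginary parts gives $b\|\one_Y\varphi\|^2\le\iota$. Hence $n^{-2}\le\|(h-E_N)\varphi\|\le C\sqrt{N\iota}$, so that $\|G^Y\|\le CNn^4$. The condition now follows from the identity
\[
2ib\,(\phi_X-S_{XX})^{-1}=(\omega_X-w)\,G^Y_{XX}\,(\omega_X-w)-(\omega_X-w).
\]

We close $X$ at time $t_2$ with its true potential. No frozen site remains. The rows of $P$ on the other sites change by $O(\eta^{1/6})$ in $\ell^1$, and $\eta^{1/6}\le N^{-600}$. Hence w.h.p.\ the new state satisfies
\begin{equation}\label{eq:start}
\max_{x,y}|S_{xy}-S^O_{xx}\one_{x=y}|+\max_xq_x+\|P-a\hk\hk^T\|\le N^{-400}.
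\end{equation}

\subsection{Flatness}

For a symmetric unitary $m\times m$ matrix $S$, define $R$ and $P$ with all sites active. Let $\mathbf 1$ be the vector of ones. We call $S$ \emph{flat} if
\[
\max_{x,y}|S_{xy}-\xi\one_{x=y}|\le2m^{-1/10}\qquad\text{and}\qquad
\Big\|P-\frac{\kappa_*}m\mathbf 1\mathbf 1^T\Big\|\le2m^{-2/25}.
\]

\begin{proposition}\label{prop:flat}
There are $m_0$ and $c>0$ such that the following holds for every fixed $m\ge m_0$. If $I$ is a uniformly random set of $m$ sites, independent of $\omega$, then
\[
\limsup_{N\to\infty}\pp(S^I\text{ is not flat})\le e^{-m^c}.
\]
\end{proposition}

\begin{proof}
\emph{Step 1: The last run.} We start from \eqref{eq:start} and run without freezing until $m$ sites remain. Let $m_i=2^im$. Stage $i$ is the period in which the number of open sites falls from $2m_i$, or from its initial value, to $m_i$. There are at most $N$ stages. Put
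\[
\eps_i=\max\{N^{-100},m_i^{-1/10}\},\qquad\text{so that}\qquad\sum_{j\ge i}\eps_j^{\alpha}\le C\eps_i^{\alpha-1/100}\quad(\alpha\ge1/2).
\]
Let $\Pi=\hk\hk^T/\langle\hk,\mathbf 1\rangle$, formed on the currently open sites. We claim that throughout stage $i$,
\begin{equation}\label{eq:boot}
|S_{xy}-S^O_{xx}\one_{x=y}|\le\eps_i,\qquad q_x\le\eps_i^3,\qquad\|P-\Pi\|\le\eps_i^{0.8}.
\end{equation}

Stop the run at the first violation. Until then it is $\eps_i$-admissible, with $\delta=C(N^{-1/4}+\eps_i)^J\le\eps_i^2$. Stage $i$ lasts at most one unit of time, except with probability $e^{-cm_i}$. By Lemma~\ref{lem:run}, all sites are lucky in that stage and $\sup_t\|M_t\|\le2\eps_i^{0.9}$, except with probability $Cm_i\eps_i^{-1}\exp(-\eps_i^{-1/20})$. These probabilities sum to at most $e^{-m^c}+o(1)$. We show that no violation occurs outside the exceptional events.

In stage $j$, \eqref{eq:boot} gives $(P^3)_{xx}=\langle Pe_x,PPe_x\rangle\le\eps_j^{0.8}q_x+C/m_j\le C\eps_j^{3.8}$. Summing \eqref{eq:entry} and \eqref{eq:q} over the stages $j\ge i$, we bound the first two quantities in \eqref{eq:boot} by $C\eps_i^{1.3}$ and $C\eps_i^{3.2}$.

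For the third, let $g\perp\hk$ be a real unit vector supported on the currently open sites. It is annihilated by $\Pi$ at all earlier times, so $\|P_rg\|\le\eps_j^{0.8}$ in stage $j$. By \eqref{eq:ric} and \eqref{eq:start},
\[
|\langle g,Pg\rangle|\le N^{-400}+\sum_{j\ge i}\big(C\eps_j^{1.6}+2\eps_j^{0.9}\big)\le C\eps_i^{0.89}.
\]
A general real unit vector is $f=g+\alpha\mathbf 1$ with $g\perp\hk$ and $\|g\|,\|\alpha\mathbf 1\|\le C$. Since no site is frozen, unitarity gives $(P\mathbf 1)_x=\kappa_x=\hk_x+O(\eps_i)$. Therefore
\[
\langle f,Pf\rangle=\alpha^2\langle\hk,\mathbf 1\rangle+O(\eps_i^{0.89})=\langle f,\Pi f\rangle+O(\eps_i^{0.89}).
\]
For large $m_0$ and $N$, all three bounds improve on \eqref{eq:boot}. This proves the claim. The remaining sites were typical at time $t_1$, so the final matrix is flat for large $N$.

\emph{Step 2: The law of the final state.} Let $I_*$ be the set of the $m$ sites with the latest clocks. At each of the times $t_1$ and $t_2$ we froze or closed a vanishing fraction of the active sites, chosen independently of their remaining clock times. Hence w.h.p.\ the final open set is $I_*$, and the final matrix is $S^{I_*}$.

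Let $\mathcal T=\{x:\theta_x>t_*\}$. Given $\mathcal T$ and $\omega$, the set $I_*$ is a uniform $m$-subset of $\mathcal T$. So the joint law of $I_*$, $\mathcal T\setminus I_*$ and $\omega_{I_*^c}$ has density $e^{-mt_*}\binom nm/\binom{|\mathcal T|}m$ with respect to the corresponding law for an independent uniform set, up to the negligible event $|\mathcal T|<m$. This density tends to one in probability. Thus the total variation distance between the laws of $S^{I_*}$ and $S^I$ tends to zero.
\end{proof}

\section{Identification of the limit}\label{sec:limit}

\subsection{A consistent family}

Pass to a subsequence of $N$ along which, for every $m$, the law of $S^I$ for a uniform $m$-tuple $I$ converges to a law $\mathsf P_m$. These laws are invariant under permutations. Flatness is a closed condition, so $\mathsf P_m(\text{flat})\ge1-e^{-m^c}$ for $m\ge m_0$.

Closing the last site with an independent \emph{uniform} phase maps $\mathsf P_m$ to $\mathsf P_{m-1}$. To see this, note that $\phi(t)$ is uniform when $t$ has a suitable Cauchy law $\nu$. Giving the law $\nu$ to one uniformly chosen site among $n'=n-m+1$ multiplies the density of the potential by $\frac1{n'}\sum_x\frac{d\nu}{d\gamma}(\omega_x)$. This factor tends to one in $L^1$, and the map \eqref{eq:one} is almost surely continuous.

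By Kolmogorov's theorem there are matrices $S^m$ with laws $\mathsf P_m$, and phases $\phi_m=e^{2i\vartheta_m}$ with $\vartheta_m$ i.i.d.\ uniform on $\rr/2\pi\mathbb Z$, such that:
\begin{itemize}
\item $S^{m-1}$ arises from $S^m$ by closing the site $m$ with the phase $\phi_m$;
\item $(\vartheta_1,\dots,\vartheta_m)$ is independent of $(S^j,\vartheta_{j+1})_{j\ge m}$.
\end{itemize}
For a uniform phase, $\E\tau=\E\tau^2=0$ and $\E|\tau|^2=1/\kappa_u$. By permutation invariance, we may close sites in a uniformly random order when computing expectations. In this section $\|\cdot\|_p$ is the $L^p$-norm of a random variable.

\begin{lemma}\label{lem:clt}
For fixed $r$, the variables $(\sqrt m\,S^m_{xy})_{1\le x<y\le r}$ converge, with all moments, to independent circular complex Gaussians of variance $\kappa_*$.
\end{lemma}

\begin{proof}
\emph{Moments.} Let $p\ge2$. For $S^j$, put $a_j=\|P_{12}\|_p$ and $b_j=\|(P^2)_{12}\one_{\rm flat}\|_p$. If $S^j$ is flat, then $P'=P-\kappa_*j^{-1}\mathbf 1\mathbf 1^T$ has norm at most $2j^{-2/25}$ on $\ell^2$ and at most $2$ on $\ell^\infty$. By interpolation its norm on $\ell^p$ is at most $2j^{-c/p}$. We apply $P'$ to the columns of $P$ and average over both indices. This gives
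\begin{equation}\label{eq:P2}
\big\|\big((P^2)_{12}-\kappa_*\kappa_2/j\big)\one_{\rm flat}\big\|_p\le Cj^{-c/p}a_j .
\end{equation}

Start from $S^M$ and close the sites other than $1,\dots,r$ in random order until $m$ remain. Stop if the matrix is not flat, which happens with probability $O(m^{-D})$ for every $D$. Then $S_{12}$ is a martingale. By Rosenthal's inequality \cite{HH} and $\sum_u(P_{1u}P_{u2})^p\le(P^2)_{12}^p$,
\[
a_m\le Ca_M+\frac{C_p}m+C_p\sum_{j>m}\frac{b_j}j+C_p\Big(\sum_{j>m}\frac{b_j^p}j\Big)^{1/p}.
\]
Here $a_M\to0$ by flatness. By \eqref{eq:P2}, the quantity $\bar a_m=\sup_{j\ge m}a_j\le1$ satisfies $\bar a_m\le C_p/m+C_pm^{-c/p}\bar a_m$. Hence $a_m\le C_p/m$.

\emph{Limit law.} Take $M=m^2$, so that $\sqrt m\,S^M_{xy}\to0$, and apply the martingale central limit theorem \cite{HH}. Lyapunov's condition follows from the moment bounds. The covariances without complex conjugation vanish, since $\E\tau^2=0$. When $j$ sites are open, the conditional covariance of the increments of $S_{xy}$ and $\bar S_{x'y'}$ is
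\[
\frac1{j-r}\sum_{u>r}\kappa_u^{-1}R_{xu}R_{yu}\bar R_{x'u}\bar R_{y'u}.
\]
Including the terms $u\le r$ changes this by $O(j^{-3})$ in $L^1$. For $\{x,y\}=\{x',y'\}$, it equals $\kappa_*j^{-2}+o(j^{-2})$ in $L^1$ by \eqref{eq:P2}.

Otherwise one index, say $y$, occurs only once. The sum is then $(Rg)_y$, where the vector $g$ does not depend on $y$ and $\E\|g\|^2\one_{\rm flat}\le Cj^{-2}$. Averaging over $y$ shows that the sum is $O(j^{-3/2})$ in $L^2$. Since $m\sum_{j>m}j^{-2}\to1$ and $m\sum_{j>m}j^{-5/2}\to0$, the claim follows.
\end{proof}

Call $S^j$ \emph{regular} if it is flat and $\max|R_{xy}|\le j^{-2/5}$. Let $\mathcal R_m$ be the event that $S^j$ is regular for all $j\ge m$. By Lemma~\ref{lem:clt}, $\pp(\mathcal R_m)\to1$.

\subsection{Amplitudes at closed sites}

The set $\mathcal V_m=\{\psi\in\cc^m:S^m\bar\psi=\psi\}$ is a real Euclidean space of dimension $m$. Let $a=(S^m_{xm})_{x<m}$ and $\tau=(\phi_m-S^m_{mm})^{-1}$, and define
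\[
W_m\psi=(\psi_x)_{x<m}+\tau\psi_m\,a .
\]
Unitarity of $S^m$ gives $S^{m-1}\overline{\tau a}=\phi_m\tau a$. For $\psi\in\mathcal V_m$ we have $\sum_{x<m}a_x\bar\psi_x=\psi_m-S^m_{mm}\bar\psi_m$. These two identities and \eqref{eq:optical} show that $W_m$ maps $\mathcal V_m$ into $\mathcal V_{m-1}$, and that
\begin{equation}\label{eq:norm}
\|W_m\psi\|^2=\|\psi\|^2+2\re(\tau\psi_m^2).
\end{equation}

For a site $x>m$ choose $j\ge x$, let $I=\{m+1,\dots,j\}$ and $[m]=\{1,\dots,m\}$, and define the \emph{amplitude}
\begin{equation}\label{eq:amp}
\psi^m(x)=\alpha_x\,S^j_{[m]I}(\phi_I-S^j_{II})^{-1}e_x,\qquad\alpha_x=e^{i\vartheta_x}\frac{|\phi_x-\xi|}{\sqrt{\kappa_*}} .
\end{equation}
Eliminating the sites of $I$ one at a time shows that $\psi^m(x)$ does not depend on $j$, and that $\psi^{m-1}(x)=W_m\psi^m(x)$. Moreover $\psi^{m-1}(m)=\alpha_m\tau a\in\mathcal V_{m-1}$. Hence $\psi^m(x)\in\mathcal V_m$ for all $x>m$.

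Given $S^m$ and $\vartheta_1,\dots,\vartheta_m$, the pairs $(\vartheta_x,\psi^m(x))_{x>m}$ are exchangeable. By de Finetti's theorem they are conditionally i.i.d., with a random law $\mu_m$ equal to their limiting empirical measure.

\begin{proposition}\label{prop:gauss}
Let $m\ge m_0$. Almost surely on $\mathcal R_m$, the measure $\mu_m$ is the product of the uniform law and a centered Gaussian law on $\mathcal V_m$.
\end{proposition}

Lemma~\ref{lem:clt} will show that the moment tensors of $\mu_M$ are Gaussian up to a small relative error when $M$ is large. The next lemma transfers this from $M$ to a fixed $m$.

Given $S^M$, close sites in random order until $m$ remain. Let $W$ be the resulting composition of the maps $W_j$, a real linear map on $\mathcal V_M$. Put $Y=W^TW$ if all matrices encountered are regular, and $Y=0$ otherwise.

\begin{lemma}\label{lem:tensor}
For all $p\ge1$ and $M\ge m\ge m_0$, we have $\big\|\E[Y^{\otimes p}\mid S^M]\big\|\le C_{p,m}M^{p/2}$.
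\end{lemma}

\begin{proof}
All expectations are conditional on $S^M$. We first show that for every unit vector $\psi\in\mathcal V_M$ and every $p\ge2$,
\begin{equation}\label{eq:iso}
\|\langle\psi,Y\psi\rangle\|_p\le C_{p,m}.
\end{equation}
Each regular step has bounded norm, so we may assume that $m$ is large depending on $p$. Stop at the first matrix that is not regular. Let $\psi^j$ be the image of $\psi$ when $j$ sites are open, let $u_j$ be the next site to be closed, and put $\mathcal M=\max_j\|\psi^j\|^2$.

By \eqref{eq:norm}, $\|\psi^j\|^2$ is a martingale with increments at most $C|\psi^j_{u_j}|^2$. Let $\Delta_j=\psi^j_{u_j}-\psi_{u_j}$. Since $\sum_x|\psi_x|^4\le1$, the inequalities of Burkholder and Minkowski give
\[
\|\mathcal M\|_p\le C_p+C_p\Big(\sum_{j>m}\|\Delta_j\|_{2p}^4\Big)^{1/2}.
\]
Condition on $u_j=x$. Then $\Delta_j$ is the sum over $i>j$ of the martingale differences $\tau\psi^i_{u_i}S_{xu_i}$, where $u_i$ is uniform among $i-1$ sites. By regularity, their conditional variances are at most $Ci^{-9/5}\mathcal M$, and their squared moduli are at most $Cj^{-4/5}\mathcal M$. The Burkholder--Rosenthal inequality \cite{HH} gives $\|\Delta_j\|_{2p}^2\le C_pj^{-4/5}\|\mathcal M\|_p$. Hence
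\[
\|\mathcal M\|_p\le C_p+C_pm^{-3/10}\|\mathcal M\|_p .
\]
Since $\mathcal M$ is bounded for fixed $M$, this proves \eqref{eq:iso}.

Summing \eqref{eq:iso} over an orthonormal basis gives $\|\tr Y\|_p\le C_{p,m}M$. Since $\|Y\psi\|^2\le\langle\psi,Y\psi\rangle\tr Y$, we obtain
\[
\Lambda:=\sup_{\|\psi\|=1}\E\|Y\psi\|^p\le C_{p,m}M^{p/2}.
\]
For independent copies $Y_1,\dots,Y_l$ of $Y$ and a unit vector $\psi$, we have $\E\|Y_l\cdots Y_1\psi\|^p\le\Lambda^l$. By H\"older's inequality, $(\E Y^{\otimes p})^l$ maps each tensor product of unit vectors to a tensor of norm at most $\Lambda^l$. Such products span the space. Letting $l\to\infty$, we see that the symmetric operator $\E Y^{\otimes p}$ has spectral radius at most $\Lambda$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:gauss}]
\emph{Step 1: Inner products.} Let $I=\{M+1,\dots,M+r\}$, $B=S^{M+r}_{II}$ and $\tilde B=e^{-i\vartheta_I}Be^{-i\vartheta_I}$. By \eqref{eq:amp} and unitarity, the Gram matrix of the vectors $\psi^M(x)$, $x\in I$, is
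\[
g=|\alpha_I|\,\re\big[(1+\tilde B)(1-\tilde B)^{-1}\big]\,|\alpha_I| .
\]
Put $\beta_x=\sqrt{\kappa_*}\,\alpha_x/(\phi_x-\xi)$, a unimodular function of $\vartheta_x$. If $S^{M+r}$ is flat, then $g_{xx}=1+o(1)$, and for $x\ne y$
\[
g_{xy}=\frac2{\kappa_*}\re(\beta_x\beta_yB_{xy})+o(1)\max_{x'\ne y'}|B_{x'y'}| .
\]
The matrix $B$ is independent of $\vartheta_I$. Replace each $\psi^M(x)$ by zero if its norm exceeds $2$, and let $\tilde\mu_M$ be the corresponding image of $\mu_M$. After this truncation, Lemma~\ref{lem:clt} shows that the variables $\sqrt M\,g_{xy}$, $x<y$, converge with all moments to independent centered normal variables of variance $v=2/\kappa_*$. In the limit they are independent of $\vartheta_I$.

\emph{Step 2: Moment tensors.} Let $F\ge0$ be continuous on the circle with mean one. Let $D=\int\psi\otimes\psi\,d\tilde\mu_M$, and let $\mathcal W_p(D)$ be the $p$th moment tensor of the centered Gaussian law on $\mathcal V_M$ with covariance $D$. By Wick's formula, $\mathcal W_p(D)$ is a sum over pairings. Put
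\[
\mathcal C=\int F(\vartheta)\,\psi^{\otimes p}\,d\tilde\mu_M-\mathcal W_p(D).
\]
We expand $\E\|\mathcal C\|^2$ and represent each integral against $\tilde\mu_M$ by a separate sample. For odd $p$ the result is $\E[F(\vartheta_x)F(\vartheta_y)g_{xy}^p]=o(M^{-p/2})$. For even $p$, put $c_p=(p-1)!!\,(v/M)^{p/2}$. By Step 1, the following three terms are each $c_p+o(M^{-p/2})$:
\begin{itemize}
\item the squared norm of the first tensor, which has mean $\E[F(\vartheta_x)F(\vartheta_y)g_{xy}^p]$;
\item the inner product of the two tensors, which has mean $(p-1)!!\,\E[F(\vartheta_x)\prod_{i\le p/2}g_{xy_i}^2]$;
\item the squared norm of $\mathcal W_p(D)$, whose mean is a sum over two pairings. Equal pairings contribute $\E\prod_{i\le p/2}g_{x_iy_i}^2$. Unequal pairings contribute a product in which some $g_{xy}$ occurs exactly once.
\end{itemize}
In both cases, $\E\|\mathcal C\|^2=o(M^{-p/2})$.

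\emph{Step 3: Transfer to level $m$.} The pair $(S^M,\mu_M)$ is independent of $\vartheta_1,\dots,\vartheta_M$, and its law is invariant under permutations of $[M]$. Hence Lemma~\ref{lem:tensor} applies to $W=W_{m+1}\cdots W_M$ and gives
\[
\E\big[\|W^{\otimes p}\mathcal C\|^2\one_{\mathcal R_m}\big]\le C_{p,m}M^{p/2}\,\E\|\mathcal C\|^2\to0\qquad(M\to\infty).
\]
Let $\mu_{m,M}$ be the image of $\tilde\mu_M$ under $W$, and let $D_M=WDW^T$. Then
\[
W^{\otimes p}\mathcal C=\int F(\vartheta)\,\psi^{\otimes p}\,d\mu_{m,M}-\mathcal W_p(D_M).
\]
The total variation distance between $\mu_{m,M}$ and $\mu_m$ is at most $\mu_M(\|\psi\|>2)$, which tends to zero in mean.

Choose a subsequence of $M$ along which both convergences hold almost surely on $\mathcal R_m$, for all $p$ and a countable dense set of functions $F$. By \eqref{eq:iso}, $\E[\one_{\mathcal R_m}\tr D_M]$ is bounded. By Fatou's lemma, $D_M$ therefore almost surely has a finite limit point along this subsequence. Gaussian laws are determined by their moments. So for each $F$, the $\psi$-marginal of $F(\vartheta)\mu_m$ is the centered Gaussian law with this covariance.
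\end{proof}

\subsection{Proof of Theorem~\ref{thm:coe}}

Let $I=\{m+1,\dots,m+k\}$ and $B=S^{m+k}_{II}$. Let $S'$ be obtained from $S^{m+k}$ by closing $[m]$. Then $S'$ has law $\mathsf P_k$ and is independent of $\vartheta_I$.

Let $\Psi$ be the $m\times k$ matrix with columns $\psi^m(x)$, $x\in I$. We compute the $I$-block of $(\phi-S^{m+k})^{-1}$ by the two Schur complement formulas and obtain
\[
\alpha_I\big[(\phi_I-S')^{-1}-(\phi_I-B)^{-1}\big]\alpha_I=\Psi^T(\phi_{[m]}-S^m)^{-1}\Psi .
\]
Suppose that $\mu_m$ has the form given in Proposition~\ref{prop:gauss}. Conditionally on $\mu_m$, $S^m$ and $\phi_{[m]}$, the columns of $\Psi$ are then i.i.d.\ centered Gaussian and independent of $\vartheta_I$. So the right side is independent of $\vartheta_I$, and its law is invariant under conjugation by real orthogonal matrices.

As $m\to\infty$, this supposition holds with probability tending to one, and $B\to\xi$ in probability. Consider
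\[
\mathcal Z=\alpha_I\big[(\phi_I-S')^{-1}-(\phi_I-\xi)^{-1}\big]\alpha_I .
\]
The joint law of $\mathcal Z$ and $\vartheta_I$ does not depend on $m$. Hence $\mathcal Z$ is exactly independent of $\vartheta_I$, and its law is orthogonally invariant.

Put $\hat S=(S'-\xi)(1-\bar\xi S')^{-1}$. We have $\beta_x^{-2}=(\phi_x-\xi)/(1-\bar\xi\phi_x)$ and
\[
\beta_I^{-2}-\hat S=\kappa_*(1-\bar\xi\phi_I)^{-1}(\phi_I-S')(1-\bar\xi S')^{-1}.
\]
It follows that $\mathcal Z=U(1-U)^{-1}$ with $U=\beta_I\hat S\beta_I$. Thus both $U$ and $\hat S$ are independent of $\beta_I$, whose law has full support in the diagonal unitary matrices. By continuity, the law of $\beta\hat S\beta$ is the same for every diagonal unitary $\beta$, and this law is orthogonally invariant.

Every unitary matrix is a product $O_1\beta O_2$ with $O_1,O_2$ real orthogonal. Therefore $\hat S$ has law $\mathrm{COE}(k)$, whichever subsequence was chosen. Finally, by \eqref{eq:S}, the matrix $(S^I-\xi)(1-\bar\xi S^I)^{-1}$ is a constant unimodular multiple of $(\Sigma^I-\zeta)(\Sigma^I-\bar\zeta)^{-1}$. \qed

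\section{Eigenvalues and eigenvectors}\label{sec:spectrum}

We recover the eigenvalues of $h$ near $E$ from the extreme eigenvalues of its Green function restricted to $k$ random sites. Put $\ell_i=n(\lambda_i-E)$. If $\lambda_i$ does not exist, put $\ell_i=\pm\infty$ and $\varphi_i=0$.

\subsection{Proof of Theorem~\ref{thm:goe}}

\emph{Step 1: The intensity.} Averaging over the potential at one site $x$ gives
\begin{equation}\label{eq:int}
\E\,\#\{i:\ell_i\in[a,a']\}=\int_a^{a'}\E\,\gamma\big(\Sigma^{\{x\}}(E+t/n)\big)\,dt .
\end{equation}
The integrand is at most one. By Theorem~\ref{thm:coe} with $k=1$, the self-energy converges in law to the Cauchy density $\pi^{-1}\im\,(\,\cdot-\zeta)^{-1}$. By \eqref{eq:cpa}, the integrand therefore tends to $\varrho:=\varrho(E)$.

\emph{Step 2: A limiting array.} Let $x_1,x_2,\dots$ be independent uniform sites. Pass to a subsequence of $N$ along which the following objects converge jointly in law:
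\begin{itemize}
\item the points $\ell_i\in[-\infty,\infty]$;
\item the variables $\omega_j=\omega_{x_j}$, $\Phi_i(j)=\sqrt n\,\varphi_i(x_j)$ and $G_{jj'}=\langle e_{x_j},(h-E)^{-1}e_{x_{j'}}\rangle$;
\item the empirical measure $\mu$ of $(\omega_x,(\sqrt n\,\varphi_i(x))_i)$ over all sites $x$.
\end{itemize}
We keep the same names in the limit. Given $\mu$, the rows $(\omega_j,(\Phi_i(j))_i)$ are i.i.d.\ with law $\mu$. By Fatou's lemma, the matrix $(\int\Phi_i\Phi_{i'}\,d\mu)$ is at most the identity. By \eqref{eq:int}, the finite $\ell_i$ form a point process of intensity at most $\varrho$.

Let $\mathcal G_k=k^{-1}(G_{jj'})_{j,j'\le k}$. For $i>0$ let $g_i$ be its $i$th largest and $g_{-i}$ its $i$th smallest eigenvalue, with unit eigenvectors $u_{\pm i}$. From now on $o(1)$ refers to $k\to\infty$, in probability.

\emph{Step 3: The law of $\mathcal G_k$.} Let $I$ be a set of $k$ sites. Put $z=\diag((\omega_j-\zeta)^{-1})$, $\beta=z/|z|$ and $U=\beta(\Sigma^I-\zeta)(\Sigma^I-\bar\zeta)^{-1}\beta$. A direct computation gives
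\[
(\omega_I-\Sigma^I)^{-1}=\re z+(\im z)^{1/2}\,\mathcal K\,(\im z)^{1/2},\qquad\mathcal K=i\,\frac{1+U}{1-U},
\]
and $\im z_j=\pi\varrho\,\chi(\omega_j)$. By Theorem~\ref{thm:coe}, in the limit $U$ has law $\mathrm{COE}(k)$ and is independent of the $\omega_j$.

Thus $\mathcal K$ has Haar distributed orthonormal eigenvectors $o_i$. Its eigenvalues are independent of these and equal $-\cot(\theta/2)$, where $\theta$ runs over the eigenangles of $U$. The points $-k\theta/2\pi$ converge to the points $\dots<y_{-1}<0<y_1<\dots$ of $\mathrm{Sine}_1$ \cite{Meh}. So the extreme eigenvalues of $\mathcal K/k$ converge to $1/(\pi y_i)$.

Since $\int\chi\,d\gamma=1$, any fixed number of the vectors $\sqrt\chi\,o_i:=(\sqrt{\chi(\omega_j)}\,o_i(j))_j$ are asymptotically orthonormal. Approximating $\mathcal K/k$ in norm by matrices of fixed rank, we obtain for finitely many $i$ jointly
\begin{equation}\label{eq:first}
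g_i\to\varrho/y_i\ \text{ in law},\qquad u_i=\pm\sqrt\chi\,o_i+o(1).
\end{equation}
Moreover, $\max_{i,j}o_i(j)^2=O(k^{-1}\ln k)$ and $\tr|\mathcal K|=O(k\ln k)$ in probability. Hence the diagonal of $\mathcal G_k$ is $o(1)$ in norm.

\emph{Step 4: The spectral decomposition of $\mathcal G_k$.} Put $v_i=k^{-1/2}(\Phi_i(j))_{j\le k}$ and
\[
\mathcal N_K=\sum_{|\ell_i|\le K}\ell_i^{-1}v_iv_i^T .
\]
For finite $N$, the eigenvalues with $|\ell_i|>K$ contribute to $G_{12}$ a term of mean square
\[
\E\sum_{|\ell_i|>K}\ell_i^{-2}\le2/K .
\]
This bound passes to the limit. So the off-diagonal part of $\mathcal G_k-\mathcal N_K$ has mean squared Hilbert--Schmidt norm at most $2/K$. The diagonal of $\mathcal N_K$ is $o(1)$, because each $\Phi_i^2$ is $\mu$-integrable. With Step 3, it follows that $\|\mathcal G_k-\mathcal N_K\|\to0$ in probability as first $k\to\infty$ and then $K\to\infty$. By the law of large numbers,
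\begin{equation}\label{eq:bessel}
\sum_{|\ell_i|\le K}v_iv_i^T\le1+o(1).
\end{equation}
The min-max principle now gives $g_i\le1/\ell_i+o(1)$ for $i>0$, and $g_i\ge1/\ell_i-o(1)$ for $i<0$.

\emph{Step 5: Conclusion.} Take any joint subsequential limit of $(\ell_i)$ and $(g_i)$ as $k\to\infty$. By \eqref{eq:first}, it couples $(\ell_i)$ with a $\mathrm{Sine}_1$ process so that $\varrho|\ell_i|\le|y_i|$ for all $i$. Hence for every $a>0$,
\[
\#\{i:\varrho|\ell_i|<a\}\ge\#\{i:|y_i|<a\}.
\]
The right side has mean $2a$, and the left side has mean at most $2a$. So they agree almost surely, and $\varrho\ell_i=y_i$ for all $i$. Every subsequential limit of $(\varrho\ell_i)$ is therefore $\mathrm{Sine}_1$. \qed

\subsection{Proof of Theorem~\ref{thm:vec}}

We continue with the same limiting array. Step 5 shows that the $\ell_i$ are distinct and that $g_i=1/\ell_i+o(1)$. Thus
\[
\langle u_1,\mathcal N_Ku_1\rangle=\sum_{|\ell_i|\le K}\ell_i^{-1}\langle v_i,u_1\rangle^2
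\]
approaches the largest coefficient $1/\ell_1$. In view of \eqref{eq:bessel}, this forces $v_1=\pm u_1+o(1)$. Then $u_2$ is asymptotically orthogonal to $v_1$, and the same argument gives $v_2=\pm u_2+o(1)$. We continue inductively, and likewise for negative labels.

By \eqref{eq:first} and the asymptotic normality of Haar vectors, the empirical measure of the rows $(\omega_j,\Phi_{i_1}(j),\dots,\Phi_{i_r}(j))$, $j\le k$, converges to the law stated in the theorem. It also converges to the corresponding marginal of $\mu$. This proves the first assertion.

For the second, let $u(x)=\min\{n\varphi_i(x)^2,K\}$. By the first assertion, the average of $n\varphi_i^2-u$ over the cube tends to zero in probability as first $N\to\infty$ and then $K\to\infty$. The law of $u$ is invariant under the automorphisms of the cube. So its Walsh coefficients $\hat u(I)$, $I\subset\{1,\dots,N\}$, are orthogonal in $L^2(\pp)$, and their second moments depend only on $|I|$. Parseval's identity gives
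\[
\E\,\hat u(I)^2\le K^2\Big/\binom N{|I|}\le K^2/N\qquad(0<|I|<N).
\]
The function $B=B_N-n^{-1}\tr B_N$ has no Walsh coefficient with $|I|\in\{0,N\}$. Hence $\E\big(n^{-1}\sum_xB(x)u(x)\big)^2\le K^2/N$, and the claim follows. \qed

\subsection{Proof of Corollary~\ref{cor:ratio}}

We may assume $0\le F\le1$. Write
\[
\frac1n\sum_\lambda F(r(\lambda))=\int_\rr\sum_\lambda F(r(\lambda))\,\one[0<n(\lambda-E)<1]\,dE .
\]
By Theorem~\ref{thm:goe} and Fatou's lemma, the lower limit of the expectation is at least
\[
\int\varrho(E)\,dE\int F\,d\nu_{\rm GOE}=\int F\,d\nu_{\rm GOE}.
\]
The same bound for $1-F$ gives the matching upper limit. \qed

\end{document}
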